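\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Rich Hyperplanes and Dot Products in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the distinct dot products problem, up to logarithmic factors, in every dimension $d\ge4$. Any set $P\subset\RR^d$ of $N$ points contains a point $p$ such that
\[
|\{p\cdot q:q\in P\}|\gtrsim N^{2/d}.
\]
The integer grid shows that the exponent is optimal, even if $p$ is allowed to vary. The proof uses a bound for rich hyperplanes, obtained from a combinatorial analogue of successive minima, together with the incidence geometry of lines in three dimensions.
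\end{abstract}
\maketitle

\section{Introduction}

\subsection{Dot products}

Given a set $P\subset\RR^d$ of $N$ points, write
\[
\Lambda(P)=\{p\cdot q:p,q\in P\},\qquad p\cdot P=\{p\cdot q:q\in P\},\qquad D(P)=\max_{p\in P}|p\cdot P|.
\]
The grid $\{1,\dots,n\}^d$ has $|\Lambda(P)|\le dN^{2/d}$. The dot product analogue of the Erd\H os distance problem asks whether, for $d\ge2$, any set can do substantially better.

Previous work has concentrated on the plane, where the Szemer\'edi--Trotter Theorem gives $D(P)\gg N^{2/3}$.\footnote{We write $X\ll Y$ if $X\le CY$, and $X\lesssim Y$ if $X\le CL^CY$, where $C$ depends only on $d$. Here $L=\log_2(2N)$, and $N$ is the size of the point set in the statement being proved.} Hanson, Roche-Newton and Senger \cite{HRS} used a superquadratic expander to show that $|\Lambda(P)|\gtrsim N^{2/3+c}$ for a small $c>0$. The value of $c$ was raised to $7/1425$ by Kokkinos \cite{Kok} and to $7/885$ by Lu \cite{Lu}.

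Distances are much better understood. The optimal exponent was obtained by Guth and Katz \cite{GK} for $d=2$, by Tidor, Yu and Zakharov \cite{TYZ} for $d=3$, and for all $d\ge3$ in \cite{OAI}. These results do not transfer efficiently to dot products. Restricting to a popular sphere about the origin and applying \cite{OAI} gives only $|\Lambda(P)|\gg N^{2/(d+2)}$.

Our main result gives the optimal exponent for dot products in all dimensions from four onwards, and does so with one of the two points pinned.

\begin{Theorem}\label{thm:main}
Let $d\ge4$. Every set $P\subset\RR^d$ of $N$ points satisfies
\[
|\Lambda(P)|\ge D(P)\gtrsim N^{2/d}.
\]
\end{Theorem}

In fact almost every point of $P$ can serve as the pin; see Corollary \ref{cor:most}. Our method gives nothing new in the plane. In three dimensions it reaches the exponent $2/3$ only when lines through the origin contain few points.

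\begin{Theorem}\label{thm:three}
Let $P\subset\RR^3$ be a set of $N$ points, with at most $M$ on any line through the origin. Then
\[
D(P)\gtrsim\max\{N^{2/3}M^{-1/6},\,N^{4/7}\}.
\]
\end{Theorem}

\subsection{Rich hyperplanes}

A \emph{direction} is a line through the origin of $\RR^d$, that is, a point of the real projective space $\PP^{d-1}$. We identify $j$-dimensional subspaces of $\RR^d$ with $(j-1)$-flats of $\PP^{d-1}$. The direction $u$ is the \emph{pole} of the hyperplane $u^\perp$.

For a finite set $S\subset\PP^{d-1}$, put $\sigma=|S|$, and let $\sigma_j$ be the largest number of elements of $S$ in a $j$-dimensional subspace of $\RR^d$. Thus $\sigma_1=1$. A flat is \emph{$k$-rich} if it contains at least $k$ elements of $S$. We will need the following bound.

\begin{Theorem}\label{thm:rich}
For $d\ge3$ there is a constant $C$ with the following property. Let $S\subset\PP^{d-1}$, let $k\ge C(\log_2 2\sigma)^C\sigma_{d-2}$, and put $T=\sigma/k$. Then the number of $k$-rich hyperplanes is
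\[
\lesssim T+\frac1\sigma\sum_{j=1}^{d-2}\sigma_jT^{d+1-j}.
\]
\end{Theorem}

The closest earlier result is due to Elekes and T\'oth \cite{ET}, who bounded the number of suitably non-degenerate $k$-rich hyperplanes by $O(T^d/\sigma+T^{d-2})$. The second term dominates when $\sigma>T^2$, whereas we need the first term alone for $\sigma$ as large as $T^{d/2}$. Solymosi and T\'oth \cite{SoT} removed the second term for homogeneous sets. Theorem \ref{thm:rich} replaces homogeneity by information about subspaces, which an induction on the dimension can supply. See \cite{PS} for a related result on rich hyperplanes and rich lower dimensional flats.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

As in \cite{HRS}, we may assume that $P$ occupies a set $S$ of $\sigma$ directions, with $M$ points on each. Put $D=D(P)$. By Cauchy--Schwarz, a difference $q-q'$ is on average orthogonal to at least $\sigma/D$ elements of $S$. Suppose that this holds for every difference, and let $U$ be the set of directions of the differences. If the term $j=1$ dominates in Theorem \ref{thm:rich}, then
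\[
|U|\lesssim D^d/\sigma=MD^d/N.
\]
The natural lower bound $|U|\gg N$ finishes the proof when $M=1$, but in general it falls short by a factor of $M$. To recover this factor, note that the projective line joining any two elements of $S$ contains at least $M$ points of $U$. We expect about $\sigma^2$ such lines. The main term of the Guth--Katz bound allows only $|U|^2/M^4$ of them, and so $|U|\gg\sigma M^2=MN$, exactly as required.

Theorem \ref{thm:rich} applies only if the hyperplanes are richer than every subspace of dimension $d-2$. For $d\ge6$ this follows by induction, but for $d=4$ and $d=5$ the lower dimensional bounds are too weak. When $d=5$, we use only pairs $q,q'$ whose dot products occupy nearby positions in the ordered sets $p\cdot P$. This makes the hyperplanes richer by a factor of $M^{1/4}$, which matches the loss in three dimensions. When $d=4$, we use two pins at once, and show that a counterexample would force too many lines into a surface of low degree.

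\subsection{Structure of this paper}

Section \ref{sec:rich} lists the results we quote and proves Theorem \ref{thm:rich}. Theorems \ref{thm:main} and \ref{thm:three} are proved together in Section \ref{sec:dot}. Two consequences appear in Section \ref{sec:further}.

\section{Counting rich hyperplanes}\label{sec:rich}

\subsection{Tools from incidence geometry}

The following statements hold in real affine or projective space of any dimension, by generic projection.

\begin{Theorem}\label{thm:tools}
Let $X$ be a set of $n$ points and let $k\ge2$.
\begin{enumerate}
\item \emph{(Szemer\'edi--Trotter \cite{ST})} Any $m$ lines have $\ll(mn)^{2/3}+m+n$ incidences with $X$. In particular, $\ll n^2/k^3+n/k$ lines contain at least $k$ points of $X$.
\item \emph{(Beck \cite{Be})} If no line contains more than $n/2$ points of $X$, then $X$ spans $\gg n^2$ lines.
\item \emph{(Guth--Katz \cite{GK}; see \cite[Section 1.1]{DG} for this form)} If no plane contains more than $b$ points of $X$, then $\ll n^2/k^4+nb/k^3+n/k$ lines contain at least $k$ points of $X$.
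\end{enumerate}
\end{Theorem}

We also use two classical facts about surfaces: the Cayley--Salmon bound, and the description of the lines in a ruled surface. Both can be found in \cite{Kol}; see in particular Proposition 55 there.

\begin{Theorem}\label{thm:surface}
Let $Z$ be an irreducible surface of degree $\Delta\ge2$ in complex projective $3$-space. If $Z$ is not ruled, then it contains $\ll\Delta^2$ lines. If $Z$ is ruled, then every point, other than the vertex when $Z$ is a cone, lies on $\ll\Delta$ lines of $Z$.
\end{Theorem}

Say that a flat \emph{splits} a set if it contains some, but not all, of its points.

\begin{Theorem}[Matou\v sek \cite{Ma}]\label{thm:partition}
Let $B\subset\RR^e$ be finite, let $1\le i<e$, and let $b$ be an integer with $2\le b\le|B|$. Then $B$ can be partitioned into classes with sizes in $[b,2b)$ so that every flat of dimension at most $i$ splits $\ll(|B|/b)^{i/(i+1)}$ classes.
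\end{Theorem}

The simplicial partition theorem of \cite{Ma} gives this for hyperplanes. For the general case, project $B$ generically to $\RR^{i+1}$. The intersection of $B$ with any flat of dimension at most $i$ is then cut out by a hyperplane.

\subsection{Proof of Theorem \ref{thm:rich}}

As in \cite{ET} and \cite{SoT}, we count independent tuples inside the cells of a partition. The difficulty is that the points of a hyperplane within a small cell may span only a low dimensional flat. We record the scales at which the dimension drops, and choose one point at each scale. These scales play the part of the successive minima of a lattice.

\begin{proof}
Let $U$ be the set of poles of the $k$-rich hyperplanes, and let $m=|U|$. Each of these hyperplanes is spanned by points of $S$, so $m\le\sigma^{d-1}$. We may assume that $m\ge2$. Work in an affine chart containing $U$. For $s\in S$, the set $X_s=U\cap s^\perp$ lies in a $(d-2)$-flat. Call $(s,u)$ an \emph{incidence} if $u\in X_s$. The number $I$ of incidences is at least $mk$.

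\medskip
\emph{Step 1. Each $X_s$ is broken into pieces of successively smaller dimension.}

For every $B\subset U$ with $|B|\ge2$, every $1\le i\le d-2$ and every power of two $1\le r\le|B|/2$, fix a partition $\Pi(B,i,r)$ given by Theorem \ref{thm:partition} with $b=\lfloor|B|/r\rfloor$. Its classes have between $2$ and $2|B|/r$ points, and a flat of dimension at most $i$ splits $\ll r^{i/(i+1)}$ of them. For the largest $r$, the classes have at most five points.

Fix $s$. A \emph{piece of level $i$} will be a pair $(X,B)$, where $X\subset X_s\cap B$ lies in an $i$-flat. The only piece of level $d-2$ is $(X_s,U)$. A piece $(X,B)$ of level $i\ge1$ is broken up in rounds $r=1,2,4,\dots$, as follows. Initially let $R=X$. In round $r$, consider each class $B'\in\Pi(B,i,r)$. As long as $R\cap B'$ is non-empty and some $(i-1)$-flat contains at least a sixth of it, remove from $R$ the set $X'$ of points of $R\cap B'$ on that flat, and declare $(X',B')$ a piece of level $i-1$. When this stops, call $R\cap B'$ the \emph{residue} of $B'$.

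In each round a class produces $\ll L$ pieces. A non-empty residue has less than a sixth of its points on any $(i-1)$-flat, and so nothing remains after the last round. Hence the pieces of any one level partition $X_s$, and those of level $0$ are single points.

An incidence $(s,u)$ now determines a chain of pieces $(X_i,B_i)$, $0\le i\le d-2$, with $u\in X_i$. Let $r_i$ be the round in which $X_{i-1}$ was removed from $X_i$, and call $(r_1,\dots,r_{d-2})$ the \emph{type} of the incidence. There are $\lesssim1$ types. If $r_i>1$, let $B_i^*$ be the class of $\Pi(B_i,i,r_i/2)$ containing $u$, and let $R_i$ be its residue, so that $u\in R_i$. The sets $B_i$ and $B_i^*$ depend only on $u$ and the type.

\medskip
\emph{Step 2. For most incidences, all the pieces and residues are large.}

We discard three kinds of incidence. First, discard those with $|X_s|<m/(10T)$. There are at most $mk/10$ of them.

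Second, discard those for which some $B_i$ or $B_i^*$ is contained in $s^\perp$. Each of these sets has at least two points, so for a given $u$ and a given type this happens for $\ll\sigma_{d-2}$ choices of $s$. If $C$ is large enough, at most $mk/10$ incidences are lost.

Third, let $\varepsilon=cL^{-2}$ for a small constant $c>0$. Discard a remaining incidence if, for some $i$, either $X_{i-1}$ or $R_i$ has fewer than $\varepsilon|X_i|r_i^{-i/(i+1)}$ points. To count these, fix $s$ and a piece $(X,B)$ of level $i$. A class which meets $X$ and is not contained in $s^\perp$ is split by the affine span of $X$. In round $r$ there are $\ll r^{i/(i+1)}$ such classes, and each gives $\ll L$ pieces and one residue. Summing over the rounds, we lose $\ll\varepsilon L^2|X|$ points of $X$. Summing over pieces, levels and $s$, we lose at most $I/10$ incidences.

At least $mk/2$ incidences survive. We can therefore fix $u$ and a type for which $\gtrsim k$ incidences $(s,u)$ of that type survive. Since $|X_{d-2}|\gg m/T$ and $|X_0|=1$, we have
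\begin{equation}\label{eq:minima}
\prod_{i=1}^{d-2}r_i^{i/(i+1)}\gtrsim\frac mT.
\end{equation}
Also $|B_{i-1}|,|B_i^*|\ll|B_i|/r_i$. Hence, whenever $r_i>1$, each of these incidences satisfies
\begin{equation}\label{eq:density}
\frac{|B_i^*|}{|R_i|}\lesssim T_i:=T\prod_{h=i}^{d-2}r_h^{-1/(h+1)}.
\end{equation}

\medskip
\emph{Step 3. One point from each residue nearly determines $s$.}

If every $r_i$ equals $1$, then \eqref{eq:minima} gives $m\lesssim T$. Otherwise let $j$ be the largest index with $r_j>1$. For $i=j-1,\dots,1$ in turn, if $r_i=1$, define $(B_i^*,R_i)=(B_{i+1}^*,R_{i+1})$. Then for all $i\le j$ the bound \eqref{eq:density} holds, and no $(i-1)$-flat contains a sixth of $R_i$.

For each of our choices of $s$, there are consequently $\gg\prod_{i\le j}|R_i|$ tuples
\[
(u_1,\dots,u_j)\in R_1\times\dots\times R_j\subset B_1^*\times\dots\times B_j^*
\]
such that $u,u_1,\dots,u_j$ are independent. The product on the right does not depend on $s$. A given tuple arises for at most $\sigma_{d-1-j}$ choices of $s$, since $s$ is orthogonal to $j+1$ independent directions. By \eqref{eq:density} and \eqref{eq:minima},
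\[
k\lesssim\sigma_{d-1-j}\prod_{i=1}^jT_i
=\sigma_{d-1-j}T^j\prod_{h=1}^jr_h^{-h/(h+1)}
\lesssim\frac{\sigma_{d-1-j}T^{j+1}}m.
\]
Thus $m\lesssim\sigma_{d-1-j}T^{j+2}/\sigma$, which is one of the terms in the theorem.
\end{proof}

\section{Dot products}\label{sec:dot}

\subsection{Reduction to regular sets}

Call $P\subset\RR^d\setminus\{0\}$ \emph{$M$-regular} if every direction contains either $0$ or $M$ points of $P$. From now on, $S$ is the set of occupied directions, so that $N=M\sigma$, and $D=D(P)$. A point has distinct dot products with the points in its own direction, and so
\[
M\le D.
\]

\begin{Theorem}\label{thm:regular}
Let $d\ge2$ and $\gamma_d=\min\{d/4,1\}$. Every $M$-regular set in $\RR^d$ satisfies
\[
\sigma\lesssim D^{d/2}M^{-\gamma_d}.
\]
\end{Theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:three}]
We may assume $N\ge2$. Delete the origin, and group the directions dyadically by the number of points they contain. After deleting at most half of the points in the largest group, we obtain an $M'$-regular subset with $\gtrsim N$ points, for some $M'\le D(P)$. Theorem \ref{thm:regular} gives $N\lesssim D(P)^{d/2}$ when $d\ge4$. When $d=3$ it gives $N\lesssim D(P)^{3/2}(M')^{1/4}$, and we use $M'\le\min\{M,D(P)\}$.
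\end{proof}

We prove Theorem \ref{thm:regular} by induction on $d$. If $d=2$, the lines through points of $P$ that are perpendicular to an element of $S$ number at most $\sigma D$, and have $N\sigma$ incidences with $P$. By Szemer\'edi--Trotter, either $N\sigma\ll D^2$, or $\sigma\ll1$, or $N\ll D$. In each case $\sigma^2M\ll D^2$.

Now let $d\ge3$. The part of $P$ in a subspace is again $M$-regular, so induction gives
\begin{equation}\label{eq:ind}
\sigma_2\ll DM^{-1/2},\qquad \sigma_j\lesssim D^{j/2}M^{-\gamma_j}\quad(3\le j<d).
\end{equation}
Define $K$ by
\[
\sigma=KD^{d/2}M^{-\gamma_d}.
\]
We assume that $K\ge C_0L^{C_0}$ for a sufficiently large $C_0=C_0(d)$, and seek a contradiction. No implied constant below depends on $C_0$.

\subsection{A cell decomposition}

The next lemma is a standard $\varepsilon$-net argument \cite{HW}. Measuring the distance between points by the hyperplanes separating them is an idea used by Chazelle and Welzl \cite{CW}. Signs take the three values $-,0,+$.

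\begin{Lemma}\label{lem:cells}
Let $X\subset\RR^e$ have at most $N$ points, where $e\le d$. Let $\cH$ be a finite multiset of affine functions, and let $\rho\ge1$. There is a partition of $\RR^e$ into cells such that
\begin{enumerate}
\item every $j$-flat meets $\lesssim\rho^j$ cells, for $1\le j\le e$;
\item if $x,x'\in X$ share a cell, then at most $|\cH|/\rho$ members of $\cH$ have different signs at $x$ and $x'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $r=\lceil3\rho L\rceil$ members of $\cH$ independently at random, and partition $\RR^e$ according to their signs. On a $j$-flat, $r$ affine functions have $\ll r^j$ sign patterns. If more than $|\cH|/\rho$ functions have different signs at $x$ and $x'$, then these points share a cell with probability at most $\exp(-r/\rho)<N^{-2}$. Apply the union bound.
\end{proof}

\subsection{Two pins: dimensions three and four}

Let $\ell$ be the two-dimensional subspace spanned by $p,p'\in P$. The orthogonal projection $\pi_\ell(q)$ is determined by $p\cdot q$ and $p'\cdot q$, so
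\begin{equation}\label{eq:twopins}
|\pi_\ell(P)|\le D^2.
\end{equation}
A small projection produces many rich hyperplanes. Regarding $\ell$ as a line in $\PP^{d-1}$, call it \emph{$k$-special} if it contains at least $\sigma/(32Lk)$ poles of $k$-rich hyperplanes.

\begin{Lemma}\label{lem:special}
Suppose that $\sigma_{d-2}\le\sigma/8$, and that $|\pi_\ell(Q)|\le E$ for some $Q\subset P$ with $|Q|\ge N/2$. Then $\ell$ is $k$-special for some power of two $k$ with $N/E\ll k\le\sigma_{d-1}$.
\end{Lemma}

\begin{proof}
At least $\sigma/4$ directions contain at least $M/4$ points of $Q$, and at least $\sigma/8$ of these lie outside $\ell^\perp$. Group the latter according to the hyperplane which they span with $\ell^\perp$. The poles of these hyperplanes lie on $\ell$. Each group gives at least $M/4$ non-zero points of $\pi_\ell(Q)$, and different groups project to different directions. Hence there are at most $4E/M$ groups. Those of size at least $N/(64E)$ therefore contain at least $\sigma/16$ directions in total. Pigeonhole dyadically on their sizes.
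\end{proof}

In the next two proofs we put $n=D^{1/2}M^{-1/4}\ge1$. Then $\sigma=Kn^d$ and $\sigma_2\ll n^2$, so the hypothesis $\sigma_{d-2}\le\sigma/8$ holds.

\begin{proof}[Proof of Theorem \ref{thm:regular} for $d=3$]
\emph{Step 1. There are few special lines.}

Let $2\le k\le\sigma_2$. There are $\ll\sigma^2/k^3+\sigma/k$ poles of $k$-rich lines, and $\sigma/(32Lk)\ge2$. By a second application of Szemer\'edi--Trotter, the number of $k$-special lines is
\begin{equation}\label{eq:fewspecial}
\lesssim\Big(\frac{\sigma^2}{k^3}+\frac\sigma k\Big)^2\frac{k^3}{\sigma^3}
+\Big(\frac{\sigma^2}{k^3}+\frac\sigma k\Big)\frac k\sigma
\ll\frac\sigma{k^2}+1.
\end{equation}

\medskip
\emph{Step 2. Two pins which order $P$ similarly span a special line.}

Represent each $s\in S$ by its intersection $p_s$ with a fixed generic affine plane. Then $|p_s\cdot P|\le D$. Let $\cH$ consist of the $N^2$ functions $x\mapsto x\cdot(q-q')$ on this plane, where $q,q'\in P$. For distinct $s,s'\in S$, let $\delta=\delta(s,s')$ be the proportion of $\cH$ having different signs at $p_s$ and $p_{s'}$, and let $\ell$ be the line through $s$ and $s'$.

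Put $f(q)=|\{q'\in P:p_s\cdot q'<p_s\cdot q\}|$, and define $f'$ in the same way from $s'$. The pair $(f(q),f'(q))$ determines $\pi_\ell(q)$, and $\sum_q|f(q)-f'(q)|\le\delta N^2$. Discard the points with $|f(q)-f'(q)|>4\delta N$, and those in a level set of $f$ or $f'$ of size less than $N/(8D)$. A set $Q$ of at least $N/2$ points remains. Distinct values of $f'$ on $Q$ differ by at least $N/(8D)$, so each value of $f$ occurs on $Q$ with $\ll\delta D+1$ values of $f'$. Thus
\[
|\pi_\ell(Q)|\ll\delta D^2+D\le M(\delta n^4+n^2).
\]
By Lemma \ref{lem:special}, the line $\ell$ is $k$-special for a power of two $k\le\sigma_2$ satisfying
\begin{equation}\label{eq:close}
k\gg\frac{Kn^3}{\delta n^4+n^2}.
\end{equation}

\medskip
\emph{Step 3. There are many such lines.}

Apply Lemma \ref{lem:cells} to the points $p_s$, with $\rho=n$. There are $\lesssim n^2$ cells, so at least half of $S$ lies in cells containing $\gtrsim Kn$ points each. Call such a cell \emph{thin} if more than half of its points are collinear, and \emph{thick} otherwise.

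Suppose that a quarter of $S$ lies in thick cells. Apply Beck's theorem in each of them. Since a line meets $\lesssim n$ cells, we obtain $\gtrsim(Kn)\sigma/n=K\sigma$ distinct lines, each spanned by a pair with $\delta\le1/n$. By \eqref{eq:close}, each is $k$-special for some $k\gg K$. Summing \eqref{eq:fewspecial} over powers of two allows only $\lesssim\sigma$ such lines, a contradiction.

So a quarter of $S$ lies in thin cells. The corresponding lines cover at least $\sigma/8$ points, so there are $\gg\sigma/\sigma_2\gg Kn$ of them. Each has $\gtrsim Kn$ points in a single cell. List these in order. An affine function changes sign at most twice along the list, and not at all if its signs at the two ends agree. The sum of $\delta$ over consecutive pairs is therefore at most $2/n$, and some pair has $\delta\le n^{-2}$. By \eqref{eq:close}, the line is $k$-special for some $k\gg Kn$. But \eqref{eq:fewspecial} allows only $\lesssim n/K+1$ such lines, which is again a contradiction.
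\end{proof}

The interpolation argument in the next proof follows Guth and Katz \cite{GK}, in the bipartite form used by Rudnev \cite{Ru} and de Zeeuw \cite{dZ}.

\begin{proof}[Proof of Theorem \ref{thm:regular} for $d=4$]
By \eqref{eq:ind}, we have $\sigma_2\ll\sqrt\sigma$ and $\sigma_3\lesssim n^3\le\sigma/K$.

\medskip
\emph{Step 1. There are $\gtrsim\sigma^2$ special lines, with $\lesssim\sigma$ in any plane.}

Let $k_0=A\sqrt\sigma$, where $A=C_1L^{C_1}$ and $C_1$ is a large constant chosen before $C_0$. For $k\ge k_0$, Theorem \ref{thm:rich} bounds the number of $k$-rich planes in $\PP^3$ by $\lesssim\sigma/k+\sigma^3/k^4+\sigma_2\sigma^2/k^3$. Summing dyadically, the number of pairs of points of $S$ which lie in a $k_0$-rich plane is
\[
\lesssim\sigma\sigma_3+\frac{\sigma^3}{k_0^2}+\frac{\sigma_2\sigma^2}{k_0}
\lesssim\sigma^2\Big(\frac1K+\frac1A\Big),
\]
with implied constants independent of $C_1$. By Beck's theorem, $S$ therefore spans $\gg\sigma^2$ lines which lie in no $k_0$-rich plane. A plane contains at most $k_0^2\lesssim\sigma$ of these lines. By \eqref{eq:twopins}, Lemma \ref{lem:special} and pigeonholing, a set $\cL$ of $\gtrsim\sigma^2$ of them are $k$-special for the same $k$, where
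\[
K=N/D^2\ll k\le\sigma_3.
\]

\medskip
\emph{Step 2. The poles of the $k$-rich planes lie on a surface of low degree.}

If a plane contains a $(k/2)$-rich line $E$, then its pole lies on the line $E^\perp$. There are $\ll\sigma^2/k^3+\sigma/k$ such lines.

In any other $k$-rich plane, choose $k$ points of $S$. By Beck's theorem, $\gg k$ of them each lie on $\gg k$ of the lines which they span. For a fixed $s\in S$, projecting from $s$ and applying Szemer\'edi--Trotter shows that $s$ plays this role in $\ll\sigma^2/k^3+\sigma/k$ planes. Hence there are $\ll\sigma^3/k^4+\sigma^2/k^2$ planes of this second kind.

By counting coefficients, any $a$ lines and $b$ points of $\PP^3$ lie on a surface of degree $\ll a^{1/2}+b^{1/3}$. All the poles thus lie on a surface $Z$ of degree
\[
\Delta\ll\frac\sigma{k^{4/3}}+\Big(\frac\sigma k\Big)^{2/3}\lesssim K^{-1/3}\frac\sigma k,
\]
where we used $k\gg K$ and $\sigma/k\gtrsim K$.

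\medskip
\emph{Step 3. The surface contains too many lines.}

Each line of $\cL$ has at least $\sigma/(32Lk)>\Delta$ points on $Z$, and so lies in $Z$. Consider a complex irreducible component of $Z$, of degree $\Delta'$. If it is a plane, it contains $\lesssim\sigma$ lines of $\cL$, by Step 1 and the fact that a non-real plane contains at most one real line. Otherwise it contains $\ll(\Delta')^2+\sigma\Delta'$ of them by Theorem \ref{thm:surface}, because each line of $\cL$ passes through two points of $S$. Summing over the components gives
\[
\sigma^2\lesssim|\cL|\lesssim\Delta^2+\sigma\Delta\lesssim\sigma^2/K,
\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:regular} in dimensions five and higher}

\begin{proof}
Now $d\ge5$ and $N=KD^{d/2}$. Put
\[
\rho=M^{1/4},\qquad t=D/\rho\ge D^{3/4}.
\]
We will use the following consequences of \eqref{eq:ind}:
\begin{equation}\label{eq:sub}
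\sigma_j\lesssim t^{j-1}\quad(1\le j<d),\qquad
\sigma_{d-2}\lesssim\frac{D^{(d-2)/2}}{M^{3/4}}=\frac\sigma{Kt},\qquad
\sigma_{d-1}\lesssim\frac\sigma{K\sqrt D}.
\end{equation}

\medskip
\emph{Step 1. A large subset of $P$ splits into blocks of points with similar ranks.}

For each $s\in S$ choose $p_s\in P\cap s$, and let $r_s(q)$ be the position of $p_s\cdot q$ in the ordered set $p_s\cdot P$. Apply Lemma \ref{lem:cells} to $P$ and the functions $x\mapsto p_s\cdot x-c$, where $s\in S$ and $c\in p_s\cdot P$. There are at most $\sigma D$ such functions, so points $q,q'\in P$ in the same cell satisfy
\begin{equation}\label{eq:ranks}
\sum_{s\in S}|r_s(q)-r_s(q')|\le\sigma t.
\end{equation}

Each direction meets $\lesssim\rho$ cells. Consider the sets obtained by intersecting $P$ with one direction and one cell. Those of size $\gtrsim M/\rho$ cover at least half of $P$. Pigeonholing dyadically and trimming, we find an integer $h\gtrsim M/\rho$ and a subset $Q\subset P$, with $|Q|\gtrsim N$, which meets each of these sets in $0$ or $h$ points.

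The non-empty intersections of $Q$ with the cells will be called \emph{blocks}. There are $\lesssim\rho^d$ blocks $B$, and so
\begin{equation}\label{eq:W}
W:=\sum_B|B|^2\gtrsim\frac{N^2}{\rho^d}.
\end{equation}
Since $d\ge5$ and $M\le D$, this implies
\begin{equation}\label{eq:room}
\frac Wt\gtrsim KN\frac{D^{(d-2)/2}}{M^{(d-1)/4}}\ge KN\frac{D^{3/2}}M\ge KN\frac D{\sqrt M}.
\end{equation}

\medskip
\emph{Step 2. Many differences within blocks are poles of rich hyperplanes.}

Fix a block $B$ and a point $q_0\in B$. By \eqref{eq:ranks}, at least half of the pairs $(s,q)\in S\times B$ satisfy $|r_s(q)-r_s(q_0)|\le2t$. On these pairs, $(s,r_s(q))$ takes at most $5t\sigma$ values. Apply Cauchy--Schwarz and sum over blocks. This gives at least $\sigma W/(20t)$ triples $(s,q,q')$ such that $q,q'$ share a block and $p_s\cdot(q-q')=0$.

The number of these triples in which $q$ and $q'$ are linearly dependent is at most $\sigma N+NM\sigma_{d-1}\lesssim\sigma N\sqrt D$. This is negligible, by \eqref{eq:room}. Pigeonholing the other triples, we obtain $k\ge1$ and a set $\cG$ of linearly independent pairs $(q,q')$, each within a block, such that every hyperplane $(q-q')^\perp$ is $k$-rich and
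\begin{equation}\label{eq:G}
k|\cG|\gtrsim\sigma W/t.
\end{equation}
Put $\alpha=|\cG|/W\le1$ and $T=\sigma/k$. From $k\le\sigma_{d-1}$ and \eqref{eq:G},
\begin{equation}\label{eq:T}
K\sqrt D\lesssim T\lesssim\alpha t.
\end{equation}
Let $U\subset\PP^{d-1}$ be the set of directions of $q-q'$, for $(q,q')\in\cG$.

\medskip
\emph{Step 3. The set $U$ is small, and has few points on any line or plane.}

By \eqref{eq:sub} and \eqref{eq:T}, we have $k\gtrsim\sigma/t\gtrsim K\sigma_{d-2}$. Theorem \ref{thm:rich} therefore applies, and gives
\[
\sigma|U|\lesssim\sigma T+\sigma_{d-2}T^3+\sum_{j=1}^{d-3}\sigma_jT^{d+1-j}.
\]
Every term is $\lesssim T^4t^{d-4}$. For the terms in the sum, use $\sigma_j\lesssim t^{j-1}$ and $T\lesssim t$. For the other two, note that $t^{d-4}\ge D^{(d-3)/2}M^{-1/4}$, so that the lower bound in \eqref{eq:T} gives $\sigma\lesssim T^3t^{d-4}$ and $\sigma_{d-2}\lesssim Tt^{d-4}$. Consequently
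\begin{equation}\label{eq:U}
|U|\lesssim\frac{\alpha^4t^d}\sigma=\frac{\alpha^4NM}{K^2\rho^d}.
\end{equation}

Next, let $V\subset\RR^d$ be a subspace of dimension $i\in\{2,3\}$. If $u\in U\cap V$, then $u^\perp$ contains $V^\perp$. Since $\sigma_{d-2}\le k/2$, at least $(k/2)^{i-1}$ tuples in $S^{i-1}$ span $u^\perp$ together with $V^\perp$. Each such tuple determines $u$. Hence
\begin{equation}\label{eq:flats}
\text{$U$ has at most $2T$ points on a line, and at most $4T^2$ on a plane.}
\end{equation}

\medskip
\emph{Step 4. Pairs on rich affine lines can be removed.}

The affine line through a pair in $\cG$ misses the origin, so it contains at most $\sigma_2$ points of $P$. For $\kappa\ge2$, Szemer\'edi--Trotter and a dyadic summation show that the number of pairs in $\cG$ whose line contains more than $\kappa$ points of their block is
\[
\ll\sum_B\Big(\frac{|B|^2}\kappa+|B|\sigma_2\Big)\le\frac W\kappa+N\sigma_2.
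\]
By \eqref{eq:G}, \eqref{eq:room} and \eqref{eq:ind}, we have $|\cG|\gtrsim W/t\gtrsim KN\sigma_2$. Take $\kappa$ to be a large constant multiple of $1/\alpha$, and remove these pairs. This leaves a set $\cG'$ of at least $\alpha W/2$ pairs. Given $q$ and $u$, at most $\kappa$ pairs $(q,q')\in\cG'$ have direction $u$.

In particular $\alpha W/2\le N|U|\kappa$. With \eqref{eq:W} and \eqref{eq:U}, this gives $\alpha^2M\gtrsim K^2$. Therefore $\alpha h\gtrsim KM^{1/4}$, and so
\begin{equation}\label{eq:ah}
\alpha h\ge16.
\end{equation}

\medskip
\emph{Step 5. The set $U$ has many rich lines.}

Consider a block $B$ and a two-dimensional subspace $\ell$ spanned by two of its points. Put
\[
b=|B\cap\ell|,\qquad g=|\cG'\cap(B\cap\ell)^2|,\qquad y_\ell=|U\cap\ell|.
\]
The set $B\cap\ell$ occupies $b/h\ge2$ directions, so it contains $b(b-h)\ge b^2/2$ linearly independent ordered pairs. Summing over all $(B,\ell)$, we get $\sum b^2\le2W$ and $\sum g\ge\alpha W/2$. Call $(B,\ell)$ \emph{good} if $g\ge\alpha b^2/8$. The sum of $g$ over the good pairs is at least $\alpha W/4$.

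To count the pairs $(q,q')$ contributing to $g$, first choose $q$ and the direction of $q-q'$. There are then at most $\kappa$ choices for $q'$. There are also at most $b/h$ choices, since an affine line missing the origin meets each direction at most once. Thus $g\le by_\ell\kappa$ and $g\le b^2y_\ell/h$. For a good pair, the first bound gives $g^2\le(8g/\alpha)y_\ell^2\kappa^2$, and so the two bounds yield
\[
g\ll\alpha^{-3}y_\ell^2,\qquad y_\ell\ge\alpha h/8.
\]
Each $\ell$ meets $\lesssim\rho^2$ blocks, and therefore
\begin{equation}\label{eq:many}
\alpha^4W\lesssim\rho^2\sum_{\ell:\,y_\ell\ge\alpha h/8}y_\ell^2.
\end{equation}

\medskip
\emph{Step 6. An application of the Guth--Katz bound.}

By \eqref{eq:ah}, we may apply Theorem \ref{thm:tools}(3) to $U$ in each dyadic range of $y_\ell$. Using \eqref{eq:W}, \eqref{eq:flats} and \eqref{eq:many}, we find that
\[
\frac{\alpha^4N^2}{\rho^d}\lesssim\rho^2\Big(\frac{|U|^2}{(\alpha h)^2}+\frac{|U|T^2}{\alpha h}+|U|T\Big).
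\]
Substitute \eqref{eq:U}, $h\gtrsim M/\rho$ and $T\lesssim\alpha D/\rho$, and divide by the left hand side. The result is
\[
1\lesssim\frac{\alpha^2}{K^4\rho^{d-4}}+\frac{\alpha\rho D^2}{K^2N}+\frac{\alpha\rho MD}{K^2N}.
\]
Since $\alpha\le1$ and $\rho MD\le\rho D^2\le D^{9/4}\le N/K$, each term is at most $K^{-3}$. This contradiction completes the induction.
\end{proof}

\section{Further results}\label{sec:further}

Because Theorem \ref{thm:main} is a pinned statement, it also limits the number of bad pins.

\begin{Corollary}\label{cor:most}
Let $d\ge4$, and let $P\subset\RR^d$ have $N\ge2$ points. For any $E\ge1$,
\[
|\{p\in P:|p\cdot P|\le E\}|\lesssim E^{d/2}.
\]
In particular, all but $N/\log N$ points $p\in P$ satisfy $|p\cdot P|\gtrsim N^{2/d}$.
\end{Corollary}

\begin{proof}
The set $P'$ of such points has $D(P')\le E$. Apply Theorem \ref{thm:main} to $P'$.
\end{proof}

We have not been able to prove that $|\Lambda(P)|\gtrsim N^{2/3}$ for all $P\subset\RR^3$. The optimal exponent does hold if the origin may be moved to a suitable point of $P$.

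\begin{Corollary}
Every set $P\subset\RR^3$ of $N\ge2$ points contains points $p$ and $z$ such that
\[
|\{(p-z)\cdot(q-z):q\in P\}|\gtrsim N^{2/3}.
\]
\end{Corollary}

\begin{proof}
If a line contains more than half of $P$, take distinct $p$ and $z$ on it. Otherwise, by Beck's theorem, some $z\in P$ lies on $\gg N$ lines spanned by $P$. Choose one other point of $P$ on each of these lines, translate by $-z$, and apply Theorem \ref{thm:three} with $M=1$.
\end{proof}

\end{document}
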